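\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{prop}{section}
\def\Ga{\Gamma}
\def\Om{\Omega}
\def\De{\Delta}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\om{\omega}
\def\de{\delta}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\X{\mathcal X}
\def\Sw{\mathfrak S}
\def\AGL{\operatorname{AGL}}
\begin{document}
\title{Symmetries of Switching Classes and Reconstruction of Large Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The switching deck of a graph on $n$ vertices consists of the $n$ unlabelled
graphs obtained by exchanging edges and non-edges at a single vertex.
Stanley's vertex-switching reconstruction conjecture says that the deck
determines the graph when $n>4$. We prove the conjecture for all sufficiently
large $n$.
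\par
A counterexample gives a function on the $n$-cube that is annihilated by the
switching operator and supported on two orbits of the symmetry group of the
switching class. We bound the number of orbits of a normal subgroup on this
support from below, in terms of its number of orbits on vertices. The bound
forces nested systems of large cells, each with at most two orbits, and a
dimension count shows that such systems cannot exist.
\end{abstract}

\section{Introduction}
To switch a graph at a vertex $v$ is to delete the edges at $v$ and insert the
non-edges at $v$. In 1985 R. Stanley \cite{St} asked whether a graph with $n>4$
vertices is determined up to isomorphism by its switching deck, the multiset of
isomorphism types of its $n$ switchings. He showed by linear algebra that it is
whenever $4\nmid n$. For $4\mid n$ the answer is known for disconnected graphs
and under various degree conditions (I. Krasikov \cite{K1,K2}), for regular and
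triangle-free graphs (M. Ellingham and G. Royle \cite{ER}), and for $n=8$ and
$12$ (P. Niesink \cite{Ni}, by computer). The problem has remained open for
every other multiple of four; see \cite{CDS} for a recent account.
\par
In this paper we show that {\em there is a constant $n_0$ such that every graph
with at least $n_0$ vertices is determined by its switching deck} (Proposition
7.2). We do not compute $n_0$, so finitely many orders are left undecided. The
proof depends on the classification of finite simple groups, through published
results on primitive groups, chiefly those of A. Mar\'oti \cite{Ma}.
\par
We start (in \S2) with Stanley's operator, which attaches to a counterexample a
function $f$ supported on two orbits of a group $\Ga$ of signed permutations.
Counting arguments of the kind introduced by V. M\"uller \cite{Mu}, and
developed in \cite{ACKR,KR}, show that the support of $f$ has at least
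$2^{n/2}$ points. This is no contradiction, since $\Ga$ may be much larger. Our
main tool is an extension of that bound: a suitable normal subgroup with $\om$
orbits on vertices has, up to a constant factor, at least $2^{\om/2}$ orbits on
the support (Proposition 5.3). The group theory needed for it occupies \S3 and
\S4. In \S6 we use the bound to find normal subgroups with few orbits, linked
at most in pairs, and in \S7 we obtain a contradiction from three such
subgroups.
\par
There are analogous problems for digraphs \cite{BM,MS} and signed graphs
\cite{BM,CDS}, which we do not consider.

\section{The Switching Operator}
All logarithms are to base 2. Let $G$ be a graph on a set $V$ of $n>4$
vertices, and let $M$ be its Seidel matrix, with entries $0$ on the diagonal,
$-1$ at edges and $1$ at non-edges. For $x\in\{\pm1\}^V$ let $G_x$ be the graph
with Seidel matrix $(x_uM_{uv}x_v)$, and let $x^v$ be $x$ with the sign at $v$
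reversed. Let $\Ga$ be the group of signed permutation matrices that commute
with $M$. It acts on $V$ and on $\{\pm1\}^V$, and $G_x\cong G_y$ exactly when
$y\in\Ga x$.
\par
For $U\subseteq V$ define the switching operator by
$\Sw_Uh(x)=\sum_{v\in U}h(x^v)$. The character $\chi_T=\prod_{v\in T}x_v$ is an
eigenfunction of $\Sw_U$ with eigenvalue $|U|-2|T\cap U|$.
\par
We assume from now on that $G$ is not determined by its deck. Then there are
points $x_0,y_0$ at Hamming distance two such that $G_{x_0}$ and $G_{y_0}$ are
non-isomorphic and have the same deck. The function
$$
f=\sum_{g\in\Ga}(1_{gx_0}-1_{gy_0})
$$
is $\Ga$-invariant, has support $\X=\Ga x_0\cup\Ga y_0$, and satisfies
$\Sw_Vf=0$.

\begin{prop} Every $\Ga$-invariant polynomial of degree less than $n/2$ is
constant on $\X$.
\end{prop}
\begin{proof} Only characters of degree $n/2$ occur in $f$. So for such a
polynomial $h$ we have $0=\sum_xf(x)h(x)=|\Ga|(h(x_0)-h(y_0))$.
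\end{proof}
\begin{remark} This is Stanley's argument, and the result is a form of the
switching analogue of Kelly's lemma in \cite{ER}.
\end{remark}

If $U$ is $\Ga$-invariant, a {\em fibre over $U$} is a nonzero function on
$\{\pm1\}^U$ obtained from $f$ by fixing the other coordinates. A {\em sign
vector} on a set of vertices has entries $\pm1$ on that set and $0$ elsewhere.
Given a sign vector $p$, we can identify $x$ with the set $\{v:x_v=-p_v\}$. A
{\em trade} is a nonzero function, supported on the sets of some size $d$, that
is orthogonal to all polynomials of degree less than $d$. For this it suffices
that its sum over the supersets of each $(d-1)$-set vanish.

\begin{prop} At most two orbits of $\Ga$ on $V$ have odd size. Let $h$ be a
fibre over $U$.
\newline
1. If $\chi_T$ occurs in $h$, then $|T\cap O|\ge\lfloor|O|/2\rfloor$ for every
$\Ga$-orbit $O\subseteq U$.
\newline
2. Suppose $K\le\Ga$ fixes a sign vector on $V$ and fixes each vertex outside
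$U$. Then, for a suitable $K$-fixed sign vector, the restriction of $h$ to some
$K$-invariant set is a trade.
\end{prop}
\begin{proof}
For any two orbits, the sum of $M_{uv}x_ux_v$ over $u$ in the first and $v$ in
the second is constant on $\X$. Suppose two points of $\X$ differ exactly at
$v\in O$ and $w\in O'\ne O$. Then $\sum_{u\in O''}M_{uv}x_u=0$ for every orbit
$O''\ne O'$. Hence $|O|$ is odd, as is $|O'|$ by symmetry, and all other orbits
are even. If $O$ takes part in no such pair of points, then $\Sw_Vf=0$ gives
$\Sw_Of=0$. Since $\Sw_O$ is invertible for odd $O$, there are at most two odd
orbits, each takes part in such a pair, and $\Sw_Of=0$ for even $O$.
\par
For odd $O$, the sign vector $p$ on $O$ given by
$p_v=\prod_{u\in O\setminus v}M_{uv}$ is preserved up to sign by $\Ga$. So
$(p\cdot x)^2$ is constant on $\X$, and the constant is 1 because it survives a
change in one coordinate of $O$. The equation $\Sw_Vf=0$, at the points with
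$p\cdot x=3$, now says that the part of $f$ with $p\cdot x=1$ is a trade (or
zero) in the coordinates of $O$, with $d=(|O|-1)/2$. The same holds with $-p$
in place of $p$. This proves the first part.
\par
For the second, note that $K$ fixes these vectors $p$, as they have odd inner
product with a $K$-fixed sign vector. Choose their signs so that some point of
the support of $h$ has $p\cdot x=1$ on each odd orbit in $U$, and restrict $h$
to such points. The result is annihilated by $\Sw_E$, where $E$ is the union of
the even orbits in $U$. Take any $K$-fixed sign vector on $E$, and restrict
further to the sets of the support whose intersection with $E$ is smallest.
\end{proof}

\section{Links Between Orbits}
In this section $K$ is any finite permutation group. We write $\om(K)$ for its
number of orbits and set
$$
c=0.4999,\qquad w(K)=\log|K|+c\,\om(K).
$$
The {\em gain} in passing from $K$ to a subgroup $H$ is $w(H)-w(K)$.
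\par
Two transitive $K$-sets are {\em linked} if $K$ is intransitive on their
product. A {\em giant} is $A_k$ or $S_k$ acting naturally, with $k\ge5$. A
group is {\em rich} if it is a giant or one of $S_4$, $\AGL_3(2)$, $M_{12}$, of
degrees 4, 8, 12. Rich groups are 3-transitive. An orbit of $j$-sets,
$2\le j\le k-2$, under a 3-transitive group of degree $k$ has at least $2(k-1)$
members (for $3\le j\le k/2$, apply Fisher's inequality to the derived design).
Under a giant it has at least $\binom k2$.
\par
Put $\gamma=1.497$ and $\beta=\frac15\log720=1.898\ldots$. For a finite group
$L$, let $e(L)$ be the sum of $\log k!-\beta(k-1)$ over the composition factors
$A_k$ of $L$ with $k\ge7$. We call $S_4$, $\AGL_3(2)$, $M_{12}$ and
$\AGL_4(2)$ {\em exceptional}.

\begin{prop} If $L$ is primitive of degree $b\ge2$, and is neither a giant nor
exceptional, then $\log|L|+2e(L)\le\gamma b-\beta$. For exceptional $L$ the
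same holds with $1/2$ added on the right.
\end{prop}
\begin{proof}
By \cite[Cor. 1.4]{Ma}, a primitive group not containing $A_b$ has order at
most $2^{b-1}$, unless it is one of 24 listed groups of degree at most 24.
Those groups, and the groups of degree at most 4, are checked directly. Let
$|L|\le2^{b-1}$. The assertion is clear if $e(L)=0$. If $e(L)>0$ and no $A_k$
with $k\ge11$ is a composition factor, then $b\ge13$ and
$e(L)\le0.23\log|L|$, which suffices. For $b<120$ the only remaining groups are
$A_k$ and $S_k$ on pairs \cite[App. B]{DM}, and these satisfy the inequality.
\par
Finally, by \cite[Thm. 1.1]{Ma}, a primitive group either lies between $A_m^r$
and $S_m\wr S_r$ in a product action on subsets, or is a 4-transitive Mathieu
group, or has order less than $b^{1+\lfloor\log b\rfloor}$. For $b\ge120$ this
gives $3\log|L|\le\gamma b-\beta$, and $e(L)\le\log|L|$.
\end{proof}

Let $\Om,\De$ be transitive $K$-sets with the same kernel, with sizes
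$a,b\ge2$, on which $K$ induces a group of order $2^\ell$. We call $(\Om,\De)$
a {\em rich bond} if $\Om\cong\De$ and this group is rich. We call it an
{\em ordinary bond} if
\begin{equation}
\ell\le0.499\,\bigl(2\min(a,b)+\max(a,b)-3\bigr)-0.3,
\end{equation}
and $\Om\cong\De$ in case $\min(a,b)\le3$.

\begin{prop} Suppose $\Om$ and $\De$ are linked, but cease to be so if either
is replaced by a proper quotient. Then $(\Om,\De)$ is a bond. It is also a bond
for every normal subgroup of $K$ that is transitive on both sets.
\end{prop}
\begin{proof}
If $N$ is the kernel on $\Om$, then $\Om$ is linked to the set of $N$-orbits on
$\De$. So the two kernels agree, and we may suppose them trivial. If $\Om$ and
$\De$ have a common nontrivial quotient, then by minimality they are isomorphic
and primitive. This applies when $\min(a,b)\le3$, as then $K\le S_3$.
\par
Suppose $K$ acts on $\Om$ as a giant or an exceptional group. If $\Om\cong\De$,
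then the bond is rich, or $K=\AGL_4(2)$ and (1) holds. Otherwise a point
stabilizer of $\De$ is intransitive on $\Om$ and has no fixed point there. Then
$b\ge2(a-1)$, and $b\ge\binom a2$ for a giant, and (1) follows. So we can
assume that neither action is a giant or exceptional.
\par
Take a maximal chain of block systems of $\Om$, and the corresponding series of
kernels. At a level where $m_i$ blocks are each divided into $b_i$ parts, with
primitive group $L_i$, the factor of the series is a subdirect product of $m_i$
copies of a normal subgroup of $L_i$. If $L_i$ is a giant and the factor is
nontrivial, its socle is a chief factor $A_{b_i}^r$ of $K$, with $r\mid m_i$,
and its order is at most $b_i!^r$. Write $e(K)=e'(\Om)+e''(\Om)$, where $e'$
comes from the giant levels. We claim that either (1) holds or
\begin{equation}
\ell+2e''(\Om)-e'(\Om)\le\gamma a-\beta .
\end{equation}
\par
Let the bottom level have $m$ blocks of size $t$, primitive group $L$, and
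factor $K_0$. By Proposition 3.1, each higher level contributes at most
$\beta m_i(b_i-1)$ to the left side of (2), for a total of $\beta(m-1)$. So (2)
holds if $K_0$ contributes at most $m(\gamma t-\beta)$. This can fail only if
$m\ge2$ and either $L$ is a giant and $K_0\ge A_t^m$, or $L$ is exceptional and
$|K_0|>(|L|/\sqrt2)^m$. By minimality a point stabilizer of $\De$ is transitive
on the $m$ blocks, so each of its orbits on $\Om$ meets every block in a proper
nonempty subset. Counting the images of such an orbit under $K_0$, we get
$b\ge t^m$ in the first case and $b\ge(t/\sqrt2)^m$ in the second. In both
cases $b\ge mt=a$, and $\ell\le m\log|L|+\log m!$ gives (1). (The closest case
is $t=4$, $m=2$, where $\log1152<10.179$.) This proves the claim.
\par
A chief factor $A_k^r$ with $k\ge7$ cannot lie at a giant level for both $\Om$
and $\De$. For then the set of subgroups $A_{k-1}$ of its simple factors would
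be a common quotient, and the actions would be giants. Thus
$e'(\Om)\le e''(\De)$ and $e'(\De)\le e''(\Om)$. Adding twice inequality (2)
for the smaller set to inequality (2) for the larger, we obtain (1).
\par
For the last statement, the only transitive normal subgroups of rich groups
that are not rich are $A_4$ and the regular groups of orders 4 and 8, and these
satisfy (1).
\end{proof}

We now estimate the gain from passing to the kernels of several bonds in turn.
Their first members will be partitions of one transitive set $R$, and $R$ and
their second members will be quotients of distinct orbits. If the first bond is
ordinary, it gains at least
\begin{equation}
c(a+b-2)-\ell\ge0.3-0.499(a-1).
\end{equation}
Let $\Om$ be the common refinement of the partitions used so far. Suppose the
next bond has sizes $a\le|\Om|$ and $b$, and divides each class of $\Om$ into
$g$ parts. If $g=1$ it gains at least $c(b-1)$. If $g\ge2$ it gains at least
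\begin{equation}
0.499(|\Om|-1),
\end{equation}
provided $|\Om|\ge a(a-1)$ in case it is rich. Indeed, the gain is at least
$c((g-1)|\Om|+b-1)-\log|E|$, where $E\le S_g^{|\Om|}$ has a faithful action on
$\mu=\min(a,b)$ points. For $g=2$ we use $|E|\le2^{\mu/2}$, and for $g\ge4$ we
use $|E|\le2^\ell$. For $g=3$ we use $|E|\le6^{\mu/3}$. This holds because the
normal Sylow 3-subgroup has rank at most $\mu/3$, so its centralizer has index
at most $2^{\mu/3}$, and that centralizer is abelian and so has order at most
$3^{\mu/3}$.
\par
Let $N$ be normal in a group $\hat N$. Let $R,B_1,\dots,B_q$, $q\ge2$, be
quotients of distinct $N$-orbits, such that $\hat N$ acts on $R$ and permutes
the $B_i$ transitively. Suppose $R$ and $B_1$ are linked for the stabilizer of
$B_1$. Choose a minimal linked pair of quotients for this stabilizer, and
transport it by $\hat N$. By Proposition 3.2 we get bonds $(\Om_i,\De_i)$ for
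$N$, of sizes $a$ and $b$, with kernels $N_i$. We call this a {\em star} with
centre $R$. Its gain is $w(\bigcap N_i)-w(N)$, and it is {\em uniformly rich}
if the bonds are rich and the partitions $\Om_i$ coincide.

\begin{prop} 1. A star has gain at least $0.3+c(q-2)\min(b-1,2)$, unless it is
uniformly rich with $b\ge q+2$.
\newline
2. Suppose $q\ge4$, the group $\hat N$ induces at least $A_q$ on the indices,
and the $N_i$ are not all equal. Then the gain exceeds $\log q!-2c(q-1)$, and
for $q\ge9$ it is at least $q^2/5$.
\end{prop}
\begin{proof}
If the $\Om_i$ coincide, the gain is at least $c(a-1+q(b-1))-\ell$. This gives
the first part, by (1) for ordinary bonds and by $\ell\le\log b!$ for rich ones
with $4\le b\le q+1$. Otherwise let $\Om_1\ne\Om_2$. Two ordinary bonds gain at
least $0.3$, by (3) and (4). For rich bonds, 3-transitivity shows that each
class of $\Om_2$ meets $a-1$ or $a$ classes of $\Om_1$, and in the former case
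$N_1=N_2$. So the first two bonds gain at least $c(a^2+a-3)-\log a!$ or
$c(a^2+2a-3)-2\log a!$, both of which exceed 1. Each later bond gains at least
$c(b-1)$ or $0.499(2a-1)$.
\par
In the second part the $N_i$ are pairwise distinct, by 2-transitivity. We claim
that $N_1\cap\dots\cap N_j\not\le N_{j+1}$ if $q-j\ge\max(5,b+1)$, or if $b=2$
and $q-j\ge3$. Otherwise, by symmetry, this intersection lies in every $N_i$.
The pointwise stabilizer $Z$ of $\De_1,\dots,\De_j$ in $\hat N$ then has
$[Z,N]\le\bigcap N_i$, so it normalizes each $N_i$ and fixes each index. This
makes $A_{q-j}$ a section of $S_b^j$, which is impossible.
\par
Let $d\ge2$ be the number of bonds that properly refine the current partition,
counting the first. If $b=2$, then $d\ge\max(3,q-2)$ and the gain is at least
$c(q+2^d-1)-d$. If $b\ge3$, then $a\ge3$ and $q-d\le\max(4,b)$, and by (4) the
gain is at least
$$
0.3+0.499(3\cdot2^{d-1}-d-4)+c(q-d)(b-1).
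$$
For $(q,d,b)=(6,2,3)$ we use instead the direct bound
$\min(20c-2\log6,\,17c-\log12)>4.8$. For $q=4,\dots,8$ the resulting lower
bounds are $2.29$, $2.99$, $4.8$, $6.79$, $12.2$, while $\log q!-2c(q-1)$ is
less than $1.59$, $2.91$, $4.5$, $6.31$, $8.31$. For $q\ge9$ both formulas give
at least $q^2/5$, which is enough.
\end{proof}

\section{Heavy Groups and Arrays}
Since $\om(H)$ is the dimension of the space of $H$-fixed vectors,
\begin{equation}
w(H\cap H')+w(\langle H,H'\rangle)\ge w(H)+w(H').
\end{equation}
So among the subgroups of $K$ that maximize $w$ there is a largest one, which
we denote $K^*$. We call $K$ {\em heavy} if $K=K^*$. In that case
$\de(H)=w(K)-w(H)$ is nonnegative for $H\le K$, and it bounds the gain in
passing from $H$ to any of its subgroups.
\begin{remark} This is a measuring argument in the sense of Chermak and Delgado
\cite{CD}.
\end{remark}
A subgroup $K$ of $\Ga$ is {\em split} if it fixes a sign vector $p$ on $V$. We
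then regard it as a permutation group on $V$. It is {\em full} if it consists
of all the automorphisms of $G_p$ that preserve each $K$-orbit; in this case
$K^*$ is also full. A {\em component} of $K$ is the union of the orbits in a
connected component of the relation of being linked. Unlinked orbits are joined
uniformly in $G_p$, that is, by all possible edges or by none. Hence a full
group is the direct product of its restrictions to its components.
\par
An {\em array} for a full group $K$ is a set $C\subseteq V$, partitioned into
$s$ rows and also into $k\ge4$ columns, with the following properties. (A
{\em block} is the intersection of a row and a column.)
\begin{itemize}
\item Each row lies in a $K$-orbit, and is joined uniformly to each vertex
outside $C$.
\item Two blocks in different columns are joined uniformly, in a way that
depends only on their rows.
\item The group $W_C$ of automorphisms that fix $V\setminus C$ pointwise,
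preserve each row, and permute the columns is transitive on each row.
\end{itemize}
Then $W_C=J\wr S_k\le K$, where the orbits of $J$ on a column are its blocks. A
{\em 3-cycle} of the array is an element of order 3 in $W_C$ that permutes
three columns cyclically and fixes all other vertices. Put
$$
D(s)=\log(s-1)!-c(s-1).
$$

\begin{prop} Let $K$ be full and heavy.
\newline
1. Each component with at least three orbits contains an array $C$ with
$3\le s<k$, and there is a subgroup $H^+\le K$, having the rows among its
orbits, with $\de(H^+)\le D(s)$.
\newline
2. Let $n$ be large, and suppose $K$ induces a giant of degree $k\ge\log^2n$ on
a quotient of an orbit $P$. Then $P$ lies in an array $C$ with $k$ columns.
\newline
In both cases $s\le5\log k$, and every 3-cycle of every array for $K$ with $k$
columns preserves the rows of $C$ and permutes its columns. In the first case
$H^+$ contains $W_C$ and all such 3-cycles that fix $C$ pointwise.
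\end{prop}
\begin{proof}
For the first part we may restrict $K$ to the given component. Consider a
subgroup $H\le K$, a union $C$ of $s\ge2$ orbits of $H$, and an $H$-map from
$C$ onto a set $X$ of $k$ points. We require that $H$ induce on $X$ either
$A_k$ with $k\ge5$, in which case we put $\theta=1$, or one of $S_4$,
$\AGL_3(2)$, $M_{12}$, in which case $\theta=0$. Put $\ep=1$ if some $H$-orbit
in $C$ is linked to one outside $C$, and $\ep=0$ otherwise. We call $(H,C,X)$ a
{\em frame} if
\begin{equation}
s+\ep\ge3,\qquad\de(H)\le D(\min(s,k-1))+c\ep+\theta,
\end{equation}
and if $H$ is reached from $K$ by successively taking kernels of actions on
fewer than $k$ points (on two points if $k=4$). If $H$ induces $S_k$, $k\ge5$,
and the other conditions hold with $\theta=0$, then the preimage of $A_k$ gives
a frame. Here we use the fact that a link can be lost in a normal subgroup only
if both of the linked orbits split.

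\medskip\noindent
{\em Step 1: a frame exists.}
Take an orbit linked to two others, and minimal linked pairs $(\Om_1,\De_1)$
and $(\Om_2,\De_2)$ for the two links, with $|\Om_1|\ge|\Om_2|$. A rich bond
gives a frame with $H=K$, since $D(2)+c=0$. So let both bonds be ordinary. If
$\Om_1$ does not refine $\Om_2$, then (3) and (4) give a positive gain, and if
$\Om_1=\Om_2$ then (1) does. As $K$ is heavy, $\Om_2$ is therefore a proper
quotient of $\Om_1$.
\par
Let $q=|\Om_2|$, and let $N$ be the kernel on $\Om_2$. Then
$$
\de(N)\le\min\bigl(c(q-1)-0.3,\;D(q+1)\bigr).
$$
Moreover $N$ is transitive on each of the $q$ fibres of $\Om_1\to\Om_2$, since
otherwise we could subtract a further $cq$. By minimality $\De_1$ is not linked
to $\Om_2$. So the stabilizer of an $N$-orbit on $\De_1$ is transitive on these
fibres, and we get a star. Since $0.3+c(q-2)>\de(N)$, Proposition 3.3 shows
that it is uniformly rich with $b\ge q+2$. Then $N$ gives a frame with $s=q+1$
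and $k=b$.

\medskip\noindent
{\em Step 2: a maximal frame.}
For any frame, call the $H$-orbits in $C$ rows and the fibres over $X$ columns.
Let $N$ be the kernel on $X$, and put $\lambda=\theta+\log|H:N|\le\log k!$.
Then $0\le\de(N)\le\de(H)-\theta+\lambda-cs(k-1)$. Since
$\log(k-2)!+\log k!<c(k^2-3)$, this forces $s<k$. Hence
\begin{equation}
\de(N)\le\Si(s)+c\ep,\quad\text{where}\quad
\Si(s)=\log(s-1)!+\lambda-c(ks-1).
\end{equation}
The function $\Si$ decreases for $2\le s<k$, so the right side is at most
$\Si_0=\lambda-2c(k-1)$. Any orbits of $N$ beyond those counted here lower the
bound by $c$ each.
\par
Choose a frame with $k$ maximal, and then with $s$ maximal. No orbit outside
$C$ maps onto $X$, since $D(s+1)\ge D(s)+c$ would let us add it to $C$. (The
calculation above rules out $s+1=k$.) Also:
\begin{quote}
$(*)$ no row has an invariant partition into $l$ classes, $2\le l\le k-s$,
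whose kernel induces the same group on $X$ as $H$ does.
\end{quote}
For that kernel would give a frame with more rows. Indeed
$D(s)+\log l!-c(l-1)\le D(s+l-1)$, and if $\ep$ drops then an orbit outside $C$
splits.
\par
The group $N$ is transitive on each block. Otherwise it has $l\ge2$ orbits on
each block of some row, and $ck(l-1)\le\Si_0$. If $\theta=0$ this fails because
$\Si_0<c(k-1)+0.09$. If $\theta=1$ it fails because $A_{k-1}$ is transitive on
the $l$ orbits, so that $l\ge k-1$, or $l\ge3$ when $k=5$.

\medskip\noindent
{\em Step 3: two kinds of stars.}
We shall exclude the following possibilities.
\par
(A) $\ep=1$. Let a row $P$ be linked to an $H$-orbit outside $C$, let $R$ be
one of the $z$ orbits of $N$ in the latter, and let $F$ be the group induced on
$X$ by the stabilizer of $R$. Then $F$ has index $z$ in $H/N$, and
$\de(N)\le\Si_0-c(z-1)$. By Step 2, $F$ has no fixed point. If it were
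intransitive, then $z\ge2(k-1)$, and $z\ge\binom k2$ if $\theta=1$, giving
$\de(N)<0$. So $F$ is transitive, and $R$ and the blocks of $P$ give a star
with $q=k$.
\par
(B) $\ep=0$, so that $s\ge3$, and two blocks in different columns are linked
for the stabilizer of those columns. Let one of them be $R$ and let the other
lie in the row $P$. Then $R$ and the blocks of $P$ in the other columns give a
star with $q=k-1$.
\par
In both cases (7) gives $\de(N)\le D(q+1)$. So if the star were uniformly rich
with $b\ge q+2$, then $N$ would give a frame of degree $b>k$. Hence the bound
in the first part of Proposition 3.3 applies.
\par
Suppose $\theta=0$. The gain of the star is at least $0.79$, while
$\Si(3)+c<0.6$. So $s=2$ and we are in case (A). From $\Si_0<c(k-1)+0.09$ we
then get $z=1$ and $b=2$. If the $\Om_i$ were distinct, the gain would be at
least $c(k+7)-3>\Si_0$. So they coincide, and the isomorphisms
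$\De_i\cong\Om_i$ give an invariant partition of $P$ into two classes. Its
kernel has index 2 and does not contain $N$, contrary to $(*)$.

\medskip\noindent
{\em Step 4: the alternating case.}
Now let $\theta=1$. By \cite[Thm. 5.2A]{DM}, a proper transitive subgroup of
$A_k$ has index at least $\binom k2$ for $k\ge9$, at least 15 for $k=7,8$, and
at least 6 for $k=5,6$. Any such index $z$ has $c(z-1)+0.3+c(k-2)>\Si_0$. So
$z=1$ in case (A). The second part of Proposition 3.3 now shows that the
kernels of the star coincide. In case (B) we use here that
$\Si(3)\le\log(k-1)!-2c(k-2)$, and we apply the result also to the star centred
at a block of $P$. In either case all the $H$-conjugates of our bond have a
single kernel $N'$, which is normal in $H$.
\par
We have $b\le k$. For if $b>k$, then the gain is at least
$c(q-2)(b-1)\ge ck(k-3)$ when the star is not uniformly rich. When it is
uniformly rich, $b=q+1=k+1$ and the gain is at least $ck(k+1)-\log(k+1)!$. Both
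quantities exceed $\Si_0$.
\par
Let $l\ge b$ be the number of $N'$-orbits in a block of $P$. In case (A) the
centre splits as well, so $\de(N')\ge0$ gives in both cases
$$
\Si(s)+\log\bigl(\min(l,k)!\bigr)-ck(l-1)\ge0 .
$$
The left side decreases in $s$ and in $l$. For $s+l=k$ it is at most
$\log(k-2)!+\log k!-c(k^2-k-1)<0$, and it is also negative for
$(k,s,l)=(6,3,2)$. Thus $s+l\le k-1$, and $s=2$ if $k\le6$.
\par
If $k\le6$, then we are in case (A) and $b\le3$. Since $N/N'\le S_3$, there are
at most three distinct partitions $\Om_i$, and so by primitivity just one. As
in Step 3 we get an invariant partition of $P$ into $b$ classes, contrary to
$(*)$.
\par
If $k\ge7$, let $H/N'$ act on the $kl$ orbits of $N'$ in $P$, which we now
treat as points. The group $N/N'$ is faithful on each block, and $l\le k-3$.
Hence the pointwise stabilizers of one block and of two blocks map
isomorphically onto $A_{k-1}$ and $A_{k-2}$. So each element of $A_k$ with a
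fixed point has a unique lift that is trivial on all the blocks it fixes. The
lifts that fix block $i$ and take block $j$ to block $j'$ all induce the same
bijection between these two blocks. This bijection is independent of $i$, as we
see by fixing two blocks at once. The bijections are invariant and compatible
with composition, so they define an invariant partition of $P$ into $l$
classes. Again this contradicts $(*)$.

\medskip\noindent
{\em Step 5: the array.}
Since (A) and (B) are excluded and $H$ is 2-transitive on $X$, the set $C$ is
an array with $3\le s<k$. The inequality $\Si(s)\ge0$ gives $s\le5\log k$. Let
$H^+$ be the product of $W_C$ and the restriction of $N$ to $V\setminus C$.
Then
$$
\de(H^+)\le\de(N)-\log k!+cs(k-1)\le D(s).
$$
A 3-cycle of an array with $k$ columns has order 3, and for $k\ge5$ it lies in
a subgroup $A_k$ of $K$. So it lies in each of the kernels leading from $K$ to
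$H$. This gives the statements about 3-cycles.

\medskip\noindent
{\em Step 6: the second part.}
Here we keep $k$ fixed, allow any $1\le s<k$, and replace (6) by
$\de(H)\le\log s!+1$. We start with $C=P$ and the preimage of $A_k$, and
maximize $s$ subject to $P\subseteq C$. Now $\de(N)\le2k\log k$, and
$\de(N)\ge0$ gives $s\le5\log k$. Each case that was excluded above by its
gain, up to the conclusion $b\le k$, gains at least $k^2/10$, and so is still
excluded. A uniformly rich star with $b\ge q+2$ is excluded in the same way,
since it gains at least $ck(b-1)-b\log n$. The inequality for $\de(N')$ then
gives $l=O(\log k)$, and the last paragraph of Step 4 yields a frame with more
rows. Thus (A) and (B) are again impossible, and Step 5 applies.
\end{proof}

A {\em normal pair} $(U,K)$ consists of a $\Ga$-invariant set $U\subseteq V$
and a full normal subgroup $K$ of $\Ga$ that fixes each vertex outside $U$. If
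$(U,K)$ is a normal pair, so is $(U,K^*)$.

\begin{prop} Let $(U,K)$ be a normal pair with $K$ heavy, and let $C$ be as in
Proposition 4.1. Any two $\Ga$-conjugates of $C$ are disjoint or identical as
arrays. If there are $m$ of them, with union $U'$, and $W$ is the product of
their groups $W_C$, then $(U',W)$ is a normal pair. In the first case of
Proposition 4.1 there is also a normal pair $(U\setminus U',R)$, with $R\le K$
heavy, such that $\de(W\times R)\le mD(s)$.
\end{prop}
\begin{proof}
Let $C'$ be a conjugate that meets $C$. The 3-cycles of either array generate a
group that is transitive on its own rows and preserves those of the other. So
two rows that meet are equal; let $P$ be such a row. Some 3-cycle $\tau$ of $C$
moves a block $B'\subset P$ of $C'$. Then $B'$, $\tau B'$ and $\tau^2B'$ fill
up the three blocks of $C$ in $P$ that $\tau$ moves. By conjugation, any three
blocks of $C$ in $P$ form a union of blocks of $C'$, so the two systems of
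blocks agree on $P$. Hence the 3-cycles of $C'$ move points in every row of
$C$, and $C=C'$. The columns agree too, since they are determined by the
supports of these 3-cycles.
\par
It follows that $(U',W)$ is a normal pair, and that the stabilizer in $K$ of
all the rows is $W\times R_0$ for a normal pair $(U\setminus U',R_0)$. For each
array take a corresponding conjugate of $H^+$. The intersection of these $m$
groups has $\de\le mD(s)$, by (5). It lies in $W\times R_0$, and it contains
all the 3-cycles, so its orbits on $U'$ are the rows. Hence $R=R_0^*$ has the
required property.
\end{proof}

\section{Counting Orbits on the Support}
For a normal pair $(U,K)$, we now let $\om(K)$ count only the orbits in $U$.
Let $2^{\La(K)}$ be the least number of $K$-orbits in the support of a fibre
over $U$. Let $\eta(U)$ be $8|U|/n$ plus half the number of odd $\Ga$-orbits in
$U$, so that $\eta$ is additive and at most 9. We define the {\em surplus}
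$$
\si(K)=\La(K)-\tfrac12\om(K)+\eta(U).
$$
Passing to a subgroup increases $\La$ by at most the logarithm of the index. So
\begin{equation}
\si(K^*)\le\si(K)-10^{-4}(\om(K^*)-\om(K)).
\end{equation}
In the first case of Proposition 4.2 we have $\La(W\times R)\ge\La(W)+\La(R)$,
by counting first on $U'$ and then on its complement. Therefore
\begin{equation}
\si(W)+\si(R)\le\si(K)+mD(s)-10^{-4}(\om(W)+\om(R)-\om(K)).
\end{equation}
Finally, $\Ga$ permutes the $2\om(K)$ sign vectors on orbits in $U$ that are
fixed by $K$. An element that fixes them all acts on $U$ as an element of $K$,
by fullness. Since $\X$ consists of two $\Ga$-orbits,
\begin{equation}
\La(K)\le1+\om(K)\log(2\om(K)).
\end{equation}

\begin{prop} If every component of a normal pair $(U,K)$ has at most two
orbits, then $\si(K)\ge0$.
\end{prop}
\begin{proof}
Give $\chi_T$ the weight $\sum_P|T\cap P|/|P|$, summed over the $K$-orbits $P$.
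For $h\ne0$, let $\Theta(h)$ be the least weight of a character occurring in
$h$. By Proposition 2.2 a fibre has $\Theta\ge\om(K)/2-\eta(U)$. So it suffices
to show that the support of a $K$-invariant function $h$ has at least
$2^{\Theta(h)}$ orbits.
\par
First take a single component. If $\Theta>0$ then $h$ has mean zero, so there
are at least two orbits. If $\Theta>1$, the component has two orbits $P,P'$.
The invariant functions $h$, $\chi_Ph$, $\chi_{P'}h$ then have mean zero. They
are not all proportional, since the characters in $\chi_P\chi_{P'}h$ have
weight less than 1. So there are at least three orbits. If $\Theta>3/2$, these
four functions involve disjoint sets of characters, and there are at least
four.
\par
In general write $h=h(y,z)$, where $y$ is the restriction to one component. Let
$\chi(z)$ have the least weight $t$ among the characters occurring in the
functions $h(y,\cdot)$. Its coefficient is an invariant function of $y$ whose
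characters have weight at least $\Theta(h)-t$. So it is nonzero on at least
$2^{\Theta(h)-t}$ orbits, and over each of these there are at least $2^t$
orbits by induction.
\end{proof}

For arrays we use the following standard observation. Let $u_1,u_2,\dots$ be
functions on a finite set. Let $u^a$ be the least monomial in them, in some
monomial order, that is not orthogonal to a given function $h$. Then the
$\prod(a_i+1)$ divisors of $u^a$ are linearly independent on the support of
$h$, because pairing them with the functions $hu^{a-a'}$, $a'\le a$, gives a
triangular matrix with nonzero diagonal.

\begin{prop} Let $(U',W)$ be as in Proposition 4.2, and let $W_0$ be the
subgroup of $W$ that preserves every column.
\newline
1. $mk\le128\La(W)^2$.
\newline
2. If $3\le s<k$, then there is an integer $1\le r\le k/2$ with
$$
\si(W_0)\le r\bigl(\si(W)-mD(s)-0.007m\bigr).
$$
\end{prop}
\begin{proof}
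Fix a fibre $h$ attaining $\La(W)$. A {\em type} is a $W$-orbit of pairs
consisting of a column and a sign vector on it. Let $n_\tau(y)$ be the number
of columns on which $y$ has type $\tau$. These numbers determine the $W$-orbit
of $y$, and $\Ga$ permutes them.
\par
Each $n_\tau$ has degree at most $|U'|/mk$. So by Proposition 2.2 a monomial in
the $n_\tau$ that is not orthogonal to $h$ has at least $mk/2-1\ge mk/4$
factors. By the observation, the least such monomial involves at most $\La(W)$
variables, and a variable with exponent $a$ takes at least $a$ positive values
on $\X$. But the numbers $n_\tau(y)$ sum to $mk$, so at most $\sqrt{2mk}$
positive values occur on each of the two $\Ga$-orbits. Thus
$mk/4\le2\La(W)\sqrt{2mk}$, which is the first part.
\par
Let $B(y)$ be the product of the numbers $n_\tau(y)+1$, with one largest factor
omitted for each array. We claim that
\begin{equation}
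\log B(y)\le\La(W)+\eta(U')\quad\text{for all }y\in\X.
\end{equation}
Restrict $h$ to a trade $h_0$ on $d$-sets, using Proposition 2.2. Types are now
orbits of subsets of columns. For a nonempty type $\tau$, let $u_\tau(y)$ count
the subsets of $y$ of type $\tau$, and give $u_\tau$ weight equal to the size
of these subsets. Order the monomials by weight, then by number of factors, and
then lexicographically. A monomial of weight less than $d$ is orthogonal to
$h_0$. For weight $d$, the inner product counts the partitions of sets $y$ into
pieces of the prescribed types, each with the factor $h_0(y)$. Among the sets
in the support of $h_0$ that meet the fewest columns, take $y$ with
$(n_\tau(y))_\tau$ lexicographically least. Then $\prod u_\tau^{n_\tau(y)}$ is
the least monomial not orthogonal to $h_0$, since only the orbit of $y$
contributes to it. So $\log B(y)\le\La(W)$ for this $y$.
\par
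Now $\log B$ is $\Ga$-invariant, of degree at most $|C|$. If $|C|<n/2$, it is
constant on $\X$. Otherwise $\eta(U')\ge4$, while the values of $\log B$ at
$x_0$ and $y_0$ differ by at most 4, because a change in one column alters $B$
by a factor of at most 4. This proves (11).
\par
Write $k=j_1+\dots+j_r$ with $s-1\le j_i\le2s-3$, and divide the columns of
each array into groups of these sizes. A $W_0$-orbit inside $Wy$ is determined
by the multisets of types in the first $r-1$ groups of each array, together
with the order of the types within every group. So there are at most
$B(y)^{r-1}\prod_ij_i!^m$ such orbits, and (11) gives
$$
\si(W_0)\le r(\La(W)+\eta(U'))-m\sum_i\Bigl(\frac{j_is}2-\log j_i!\Bigr).
$$
It remains to see that $js/2-\log j!\ge s/2+D(s)+0.007$ for
$s-1\le j\le2s-3$. By concavity it suffices to check the two endpoints. The
closest case is $s=4$, $j=5$, where the two sides are $3.0931\ldots$ and
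$3.0922\ldots$.
\end{proof}

Putting these results together gives our main inequality.
\begin{prop} Every normal pair $(U,K)$ has $\si(K)\ge0$.
\end{prop}
\begin{proof}
We use induction on $|U|+|K|$. By (8) we can assume $K$ is heavy, and by
Proposition 5.1 that some component has at least three orbits. Apply
Propositions 4.1 and 4.2. The normal pairs $(U',W_0)$ and $(U\setminus U',R)$
have nonnegative surplus by induction. So $\si(W)\ge mD(s)$ by Proposition 5.2,
and the conclusion follows from (9).
\end{proof}
\begin{remark} For $U=V$ and $K=1$ this is, up to a constant factor, the bound
$|\X|\ge2^{n/2}$ mentioned in the introduction.
\end{remark}

\section{Normal Subgroups with Few Orbits}
From now on $n$ is large. We call a quantity {\em small} if it is at most
$\exp((\log\log n)^{O(1)})$, with an absolute implied constant. Small
quantities are $n^{o(1)}$, and if $t$ is small then so is
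$\exp((\log t)^{O(1)})$. We shall use the following consequence of Mar\'oti's
theorem: for large $b$, a normal subgroup of a primitive group of degree $b$ is
a giant if its order is at least $2^{b/5}$.

\begin{prop} There is a normal pair $(V,K)$ with $\om(K)$ small.
\end{prop}
\begin{proof}
Let $c'=0.49995$. For $K\le\Ga$, let $w'(K)$ be $\log|K|$ plus $c'/2$ times the
number of $K$-orbits on the $2n$ vectors $\pm e_v$. It suffices to find a split
normal subgroup $K$ with $\log|\Ga|-w'(K)$ bounded by a small quantity. For we
may enlarge $K$ to be full, and then Proposition 5.3 gives
$$
\om(K)/2-9\le\La(K)\le1+\log|\Ga|-w'(K)+c'\om(K).
$$
\par
Start with $K=\Ga$. At the outset, and after each step below, replace $K$ by
its largest subgroup maximizing $w'$, which is normal in $\Ga$. Call an orbit
of $K$ on $V$ {\em twisted} if it carries no $K$-fixed sign vector. The
stabilizer $K_u$ of a vector $e_u$ fixes $e_u+Me_u$, is full, and has index at
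most $2n$. So there are at most $5\log n$ twisted orbits. If there are none, we
are done.
\par
Let $P$ be twisted, let $O$ be the $\Ga$-orbit containing it, and put
$T=\log^{20}n$. If $|P|\le T$, the stabilizer in $K$ of all $e_v$ with $v\in O$
is the desired subgroup. Otherwise take a maximal block system on $P$ for the
stabilizer of $P$ in $\Ga$, with $b$ blocks. If $b\le T$, pass to the kernel of
$K$ on the resulting $\Ga$-invariant partition of $O$. This at least doubles
the number of orbits in $O$. Only $\log^{O(1)}n$ such steps can occur, and each
lowers $w'$ by at most $\log^{O(1)}n$.
\par
There remains the case $b>T$. By the maximality of $w'$, the group $K$ induces
a giant on the $b$ blocks. Let $H=K_u^*$. Then
$$
c'(\om(H)-\om(K))\le\log|K:H|\le\log2n+c(\om(H)-\om(K)),
$$
so $H$ has index $n^{O(1)}$ and has $O(\log n)$ orbits in $P$. By
\cite[Thm. 5.2B]{DM}, a subgroup of index $n^{O(1)}$ in $S_b$ contains the
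alternating group on an orbit of size $k=b-O(\log n)$. Apply the second part of
Proposition 4.1 to the largest $H$-orbit in $P$ lying over that orbit. We
obtain an array with $k$ columns, one of whose rows contains at least
$|O|/O(\log^3n)$ vertices of $O$.
\par
For $\alpha,\alpha'\in\{\pm e_v:v\in O\}$, define $d(\alpha,\alpha')$ as the
maximum, over the $\Ga$-orbits $O'$, of the proportion of coordinates in $O'$
at which $M\alpha$ and $M\alpha'$ differ. This is a $\Ga$-invariant
pseudometric on a transitive $\Ga$-set. Any two vertices in a row are related
by an automorphism supported on at most two columns. So every ball of radius
$2/k$ contains at least a proportion $1/O(\log^3n)$ of the points. Join two
points if their distance is at most $2/k$. The resulting graph has
$O(\log^3n)$ connected components, each of $d$-diameter $O(\log^3n)/k<1/4$.
\par
Pass to the kernel of $K$ on these components, which again lowers $w'$ by at
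most $\log^{O(1)}n$. This kernel fixes the sum of the vectors $M\alpha$ over a
component, and by the diameter bound that sum is nonzero on every $\Ga$-orbit.
So each $\Ga$-orbit contains an untwisted orbit of the kernel. By normality all
its orbits are untwisted, and it is split.
\end{proof}

In particular $\Ga$ has an orbit $O$ with $n/|O|$ small. We fix it for the rest
of the paper.

\begin{prop} Let $(U,K)$ be a normal pair with $O\subseteq U$ and $\om(K)$
small, and let $t\ge2$ be small. Then there is a normal pair $(U',K')$, with
$O\subseteq U'\subseteq U$, $K'\le K$ and $\om(K')$ small, such that $K'$ has
at least $t$ orbits in $O$, and each of its components in $U'$ meets $O$ and
has at most two orbits.
\end{prop}
\begin{proof}
We first arrange for $t$ orbits in $O$. Replace $K$ by $K^*$, and suppose there
are fewer than $t$. Take an orbit $P\subseteq O$ and a maximal block system as
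in the preceding proof, with $b$ blocks. If $b>(t\log n)^{10}$, then $K$
induces a giant on the blocks, because it is heavy. Propositions 4.1 and 4.2
then give arrays with $k=b$, $m<t$ and $s\le5\log n$. This contradicts (10) and
the first part of Proposition 5.2. So $b$ is small, and we pass to the kernel
on the corresponding partition of $O$ and repeat. There are at most
$\lceil\log t\rceil$ such steps. Each increases $\si+10^{-4}\om$ by a small
amount, and by (8) the passage to $K^*$ does not increase it. Since $\si\ge0$,
the number of orbits stays small.
\par
We now proceed in rounds. In a round we replace $K$ by $K^*$. If the components
meeting $O$ have at most two orbits, we restrict $K$ to them and stop.
Otherwise we apply Propositions 4.1 and 4.2 to one of them. If the arrays do
not cover $O$, we replace $K$ by $R$, discarding the vertices of the arrays,
and repeat the test. If they do cover $O$, the round ends, and the next one
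begins with $W_0$. The process terminates, and we must show that $\om$ stays
small.
\par
Let $\om_i,\si_i$ be the values at the start of round $i$, and let
$m_i,k_i,s_i$ belong to the arrays that end it. By (8), (9) and
$\si(W)\ge mD(s)$, we have $m_is_i\le\om_i+10^4\si_i$. So (10) and Proposition
5.2 give
$$
\om_{i+1}=m_ik_is_i\le\om_i^{O(1)},\qquad
0\le\si_{i+1}\le\frac{k_i}2(\si_i-0.007m_i).
$$
Each array of the next round lies in a component of a full subgroup of $W_0$,
hence in a single column. Every column meets $O$, so $m_{i+1}\ge m_ik_i$. Thus
the ratio $\si_i/m_i$ is at least halved in each round, and it is always at
least $0.007$. By (10) and $s_1\le5\log k_1$, we have
$\si_2/m_2=O(\log^2\om_2)$. So there are $O(\log\log\om_2)$ rounds, and the
final number of orbits is at most $\exp((\log\om_2)^{O(1)})$, which is small.
\end{proof}

\section{Reconstruction of Large Graphs}
We call the components in $U'$ of a pair given by Proposition 6.2 its
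{\em cells}. They are permuted transitively by $\Ga$. The {\em class} of a sign
vector on a cell is its orbit under the stabilizer of that cell in $\Ga$, and
we use $\Ga$ to identify the classes on different cells. If there are at least
three cells, then by Proposition 2.1 all points of $\X$ have the same multiset
of classes.

\begin{prop} Suppose there are at least three cells. For any cell $C$, any
class $\kappa$ on $C$, and any $z\in\{\pm1\}^{V\setminus C}$,
$$
\sum_{y\in\kappa}f(y,z)=0 .
$$
\end{prop}
\begin{proof}
The absolute inner products of $y$ with the fixed sign vectors on the orbits in
$C\cap O$ distinguish $n^{1-o(1)}$ classes, while the number of cells is small.
So some class does not occur on $\X$, and for that class the assertion is
trivial. As the cube is connected, it suffices to deduce the assertion for
$\kappa$ from that for a class $\kappa'$ adjacent to it.
\par
We can assume that $f(y,z)\ne0$ for some $y\in\kappa$. Then $f(\cdot,z)$ is
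supported on $\kappa$, since the multiset of classes is fixed. Sum the equation
$\Sw_Vf(y',z)=0$ over $y'\in\kappa'$. The switchings outside $C$ contribute
zero by hypothesis. Those inside $C$ contribute $\sum_{y\in\kappa}f(y,z)$ times
the positive number of neighbours that a point of $\kappa$ has in $\kappa'$.
\end{proof}

We need one more result, due to A. Razborov and E. Viola \cite{RV} (see also
\cite[Thms. 1.3 and 1.6]{MNV}). Suppose a real multilinear polynomial of degree
$d\in\{1,2\}$ has $\mu$ monomials of degree $d$ in disjoint sets of variables.
Then the probability that it takes any given value at a uniformly random sign
vector is at most a function of $\mu$ that tends to 0.

\begin{prop} There is a constant $n_0$ such that every graph with at least
$n_0$ vertices is determined up to isomorphism by its switching deck.
\end{prop}
\begin{proof}
Let $r_0$ be a large absolute constant, and suppose $G$ is a counterexample
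with $n$ sufficiently large. By Proposition 6.1 and three applications of
Proposition 6.2, we get groups $K_1\ge K_2\ge K_3$ such that $K_1$ has at least
three cells, and each orbit of $K_i$ in $O$ meets at least $r_0$ cells of
$K_{i+1}$.
\par
Let $(K,K')$ be $(K_1,K_2)$ or $(K_2,K_3)$. Fix a cell $C$ of $K$, and let
$C_1,\dots,C_r$ be the cells of $K'$ inside it. Fix $x\in\X$. Let $g$ be the
restriction of $f$ to the points that agree with $x$ outside $\bigcup C_i$ and
have the same class as $x$ on each $C_i$. All points in the support of $g$ have
the same class on $C$. The stabilizer of $C$ in $\Ga$ acts by signed
permutations on the fixed sign vectors of its one or two $K$-orbits, and the
kernel acts on $C$ as $K$ does. So the support of $g$ meets at most 8 orbits of
$K$.
\par
Let $L_i$ be the group induced on $C_i$ by its stabilizer in $K$. By fullness
it contains the restriction of $K'$ with index at most 2, and an element of the
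other coset exchanges the two $K'$-orbits of $C_i$. Let $\Pi_i$ denote
averaging over $L_i$, acting on the coordinates in $C_i$ only. We claim that
\begin{equation}
\Bigl(\prod_{i\in I}\Pi_i\Bigr)g=0\quad\text{whenever }|I|\ge50 .
\end{equation}
Call a $K$-orbit of pairs $(C_i,y|_{C_i})$ a letter. At most 8 multisets of
letters occur on the support of the function in (12). By Proposition 7.1, any
point of this support can be changed on any single cell $C_i$, $i\in I$, to a
point of the support with a different letter there. Take such a point. Changing
different letters gives different multisets, so at most 7 letters occur on the
cells in $I$. Changing the occurrences of one letter in succession also gives
different multisets, so each letter occurs at most 7 times. Hence $|I|\le49$,
proving (12).
\par
Let $\tau_i\in L_i$ represent the nontrivial coset if there is one, and
otherwise let $\tau_i=1$. For $\zeta\in\{\pm1\}^r$, let $x(\zeta)$ be obtained
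from $x$ by applying $\tau_i$ on $C_i$ whenever $\zeta_i=-1$, and put
$h(\zeta)=g(x(\zeta))$. By (12), $h\prod_i\zeta_i$ is a nonzero polynomial of
degree at most 49. So $h$ is nonzero on at least a proportion $2^{-49}$ of the
cube, and it depends on all but at most 49 of the variables. In particular some
$\tau_i$ exchanges two orbits. By conjugacy, every cell of $K'$ consists of two
orbits lying in a single $K$-orbit within $O$.
\par
Applied to $(K_1,K_2)$, this shows that the cells of $K_2$ lie in $O$. Now take
$(K,K')=(K_2,K_3)$, so that $C=C_1\cup\dots\cup C_r$. Let $p$ be a sign vector
fixed by $K$. Define a symmetric matrix $Q$, indexed by the $2r$ orbits of $K'$
in $C$, as follows. For orbits in different cells, the entry is the constant
value of the Seidel matrix of $G_p$ between them. Within a cell the entries are
0. Then $K$ preserves $Q$.
\par
For each pair $(C_i,y|_{C_i})$ whose stabilizer in $K$ preserves both orbits of
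$C_i$, mark one of the two orbits, doing so $K$-equivariantly. Let
$\xi(y)\in\mathbb R^{2r}$ be 1 on marked orbits, $-1$ on their partners, and 0
on cells with no mark. The functions
$$
\mathbf 1\cdot Q\xi,\qquad\xi\cdot Q\xi,\qquad Q\xi\cdot Q\xi
$$
are $K$-invariant, so each takes at most 8 values on the support of $g$. Let
$\alpha_i$ be the difference of the two basis vectors belonging to $C_i$. If
$x$ has no mark on $C_i$, then $h$ does not depend on $\zeta_i$. So, with
suitable signs for the $\alpha_i$, we have $\xi(x(\zeta))=\sum\zeta_i\alpha_i$,
where the sum omits at most 49 indices. Each of our three functions is thus a
polynomial in $\zeta$ that takes some value with probability at least
$2^{-52}$.
\par
Now $K$ permutes the vectors $\pm\alpha_i$, and its orbits on the cells have
size at least $r_0$. If $\mathbf 1\cdot Q\alpha_i\ne0$ for one $i$, then this
holds for at least $r_0$ indices. If $\alpha_j\cdot Q\alpha_i\ne0$ or
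$Q\alpha_j\cdot Q\alpha_i\ne0$ for one pair $i\ne j$, then the orbit of that
pair is a regular or biregular graph, and so contains at least $r_0/4$ disjoint
pairs. For large $r_0$, each of these contradicts the theorem of Razborov and
Viola. Also $\alpha_i\cdot Q\alpha_i=0$ by the definition of $Q$.
\par
Therefore $Q\alpha_1,\dots,Q\alpha_r$ are pairwise orthogonal, and they lie in
the orthogonal complement of $\mathbf 1,\alpha_1,\dots,\alpha_r$. That space
has dimension $r-1$, so $Q\alpha_i=0$ for some $i$, and hence for at least
$r_0$ indices. For each of them, every vertex of $C\setminus C_i$ is joined
uniformly to $C_i$ in $G_p$. The same is true of every vertex outside $C$,
since $C_i$ lies in one $K$-orbit. So $\tau_i$, extended by the identity,
belongs to $\Ga$, and $h$ does not depend on $\zeta_i$. As $r_0>49$, this is a
contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACKR} N. Alon, Y. Caro, I. Krasikov and Y. Roditty, Combinatorial
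reconstruction problems, {\em J. Combin. Theory Ser. B} {\bf 47} (1989),
153--161.
\bibitem{BM} J. A. Bondy and F. Mercier, Switching reconstruction of digraphs,
{\em J. Graph Theory} {\bf 67} (2011), 332--348.
\bibitem{CDS} M. Cavaleri, A. Donno and S. Spessato, Switching reconstruction
of signed graphs: net-degree and balance, arXiv:2611.13901.
\bibitem{CD} A. Chermak and A. Delgado, A measuring argument for finite groups,
{\em Proc. Amer. Math. Soc.} {\bf 107} (1989), 907--914.
\bibitem{DM} J. D. Dixon and B. Mortimer, {\em Permutation Groups}, Springer,
New York, 1996.
\bibitem{ER} M. N. Ellingham and G. F. Royle, Vertex-switching reconstruction
of subgraph numbers and triangle-free graphs, {\em J. Combin. Theory Ser. B}
{\bf 54} (1992), 167--177.
\bibitem{K1} I. Krasikov, A note on the vertex-switching reconstruction,
{\em Internat. J. Math. Math. Sci.} {\bf 11} (1988), 825--827.
\bibitem{K2} I. Krasikov, Degree conditions for vertex switching
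reconstruction, {\em Discrete Math.} {\bf 160} (1996), 273--278.
\bibitem{KR} I. Krasikov and Y. Roditty, Balance equations for reconstruction
problems, {\em Arch. Math. (Basel)} {\bf 48} (1987), 458--464.
\bibitem{Ma} A. Mar\'oti, On the orders of primitive groups, {\em J. Algebra}
{\bf 258} (2002), 631--640.
\bibitem{MS} B. D. McKay and P. Schweitzer, Switching reconstruction of
digraphs, {\em J. Graph Theory} {\bf 76} (2014), 279--296.
\bibitem{MNV} R. Meka, O. Nguyen and V. Vu, Anti-concentration for polynomials
of independent random variables, arXiv:1507.00829.
\bibitem{Mu} V. M\"uller, The edge reconstruction hypothesis is true for graphs
with more than $n\log_2n$ edges, {\em J. Combin. Theory Ser. B} {\bf 22}
(1977), 281--283.
\bibitem{Ni} P. Niesink, {\em The Vertex-Switching Reconstruction Problem},
M.Sc. thesis, University of Ottawa, 2010.
\bibitem{RV} A. Razborov and E. Viola, Real advantage, {\em ACM Trans. Comput.
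Theory} {\bf 5} (2013), Article 17.
\bibitem{St} R. P. Stanley, Reconstruction from vertex-switching,
{\em J. Combin. Theory Ser. B} {\bf 38} (1985), 132--138.
\end{thebibliography}
\end{document}
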